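\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\fa{\mathfrak a}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fp{\mathfrak p}
\newcommand\fq{\mathfrak q}
\newcommand\cC{\mathcal C}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\inv{^{-1}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title[Superrigidity of boundary maps]{Superrigidity of boundary maps for smooth actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
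Let a lattice in a higher rank semisimple Lie group $G$ act smoothly on a closed manifold $M$ of arbitrary dimension. We prove that every measurable equivariant map from the Furstenberg boundary of $G$ to the space of probability measures on $M$ is continuous, and that every such map into $M$ itself is smooth. This is a nonlinear form of the rationality theorem behind Margulis superrigidity.

We deduce global rigidity theorems for actions without invariant volume. A minimal action in which a single element has an attracting periodic point is a finite cover of the standard action on a flag manifold. Every minimal, strongly proximal subset of $M$ is a smoothly embedded flag manifold.
\end{abstract}

\maketitle

\section{{\bf Introduction}}

Fix a connected semisimple Lie group $G$ with finite center and with no simple factor of real rank less than two, a lattice $\Gamma<G$, and a minimal parabolic subgroup $P<G$. Whenever $\Gamma$ acts continuously on a compact metric space $Y$, amenability of $P$ yields a measurable $\Gamma$-equivariant map from $G/P$ to the space $\Prob(Y)$ of probability measures on $Y$ \cite[4.3.9]{Z}. We call any such map a {\em boundary map}. For actions coming from linear representations, the heart of Margulis' superrigidity theorem is the proof that suitable boundary maps are rational \cite{Ma}. Zimmer's cocycle superrigidity theorem carries this argument over to nonlinear actions, at the price of conclusions that hold only almost everywhere. Fisher and Margulis \cite{FM} point out how much would be gained if such measurable objects were continuous, and they prove continuity for small perturbations of constant cocycles. The purpose of this paper is to show that the boundary maps of smooth actions are always continuous. We assume no invariant measure, no hyperbolicity, no nearby model action and no bound on the dimension.

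Throughout, $M$ is a closed manifold on which $\Gamma$ acts by $C^\infty$ diffeomorphisms, and $\Prob(M)$ carries the weak-$*$ topology. Our main result is the following.

\begin{theorem}
\label{theorem:continuity}
Every measurable $\Gamma$-equivariant map $\Phi:G/P\to\Prob(M)$ agrees almost everywhere with a continuous map.
\end{theorem}

\noindent{\bf Remark:} The theorem fails for continuous actions on compact metric spaces. To see this, take the spectrum of the $C^*$-subalgebra of $L^\infty(G/P)$ generated by the $\Gamma$-translates of the indicator function of a small ball. It also fails for smooth actions in rank one. If a lattice in $SO(n,1)$, $n\geq2$, maps onto a Schottky group acting on the circle, there is a nonconstant equivariant measurable map from the connected space $G/P$ to the Cantor limit set \cite{BM}.

When the boundary map takes values in point masses we obtain more. By a {\em flag manifold} we mean a space $G/Q$, where $Q\supset P$ is parabolic. We allow $Q=G$.

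\begin{theorem}
\label{theorem:smoothness}
Let $F:G/P\to M$ be measurable and $\Gamma$-equivariant. Then $F$ agrees almost everywhere with the composition of the projection to a flag manifold $G/Q$ and a smooth equivariant embedding $G/Q\to M$.
\end{theorem}

Continuity allows one to test a boundary map on individual sequences in $\Gamma$, which a map defined almost everywhere does not see. This leads to our main application. Recall that a compact $\Gamma$-space is {\em strongly proximal} if the orbit closure of every probability measure on it contains a point mass.

\begin{theorem}
\label{theorem:global}
Let $Y\subset M$ be a minimal closed $\Gamma$-invariant set.
\begin{enumerate}
\item If $\inf_{\gamma\in\Gamma}\diam(\gamma O)=0$ for some nonempty relatively open set $O\subset Y$, then $Y$ is a smooth submanifold and there is a smooth equivariant finite covering from $Y$ to a flag manifold.
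\item If $Y$ is strongly proximal, then $Y$ is a smooth submanifold and is equivariantly diffeomorphic to a flag manifold.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{corollary:sink}
Suppose $\Gamma$ acts minimally on $M$. If some element of $\Gamma$ has an attracting periodic point, or if some finitely supported random walk on $\Gamma$ has a stationary measure on $M$ whose Lyapunov exponents are all negative, then the action is a finite cover of the standard action on a flag manifold.
\end{corollary}

For an arbitrary smooth action we obtain the following alternative.

\begin{corollary}
\label{corollary:alternative}
Suppose $\Gamma$ is irreducible, and let $Y\subset M$ be nonempty, closed and invariant. Then either $Y$ carries a $\Gamma$-invariant probability measure, or there is a continuous equivariant embedding $G/Q\to\Prob(Y)$ for some proper parabolic subgroup $Q$. If $G$ is simple and one element of infinite order acts equicontinuously on $Y$, then the first case holds.
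\end{corollary}

We now describe the closest earlier work. The measurable and the continuous quotients of the $\Gamma$ action on $G/P$ were determined by Margulis \cite{Ma} and Dani \cite{D}, and Nevo and Zimmer \cite{NZ} found measurable projective factors of general stationary measures. These theorems use no smoothness, and by the first example in the remark above their hypotheses cannot give Theorem \ref{theorem:continuity}. In the smooth category, local rigidity of the standard actions on flag manifolds goes back to Kanai \cite{Ka} and to Katok and Spatzier \cite{KaSp}. Gorodnik and Spatzier \cite{GS} classified the smooth actions that are continuous quotients of $G/P$ and have a differentiable sink. Brown, Rodriguez Hertz and Wang \cite{BRW2,BRW3} removed the hypothesis on sinks, and found measurable and then smooth flag manifolds in actions of low dimension. Theorem \ref{theorem:smoothness} extends their passage from measurable to smooth maps to all dimensions. Other results on actions in low dimensions include \cite{BFH,ABZ,RW}, and for actions with an invariant measure \cite{LM}. To our knowledge, Theorems \ref{theorem:continuity} and \ref{theorem:global} have not been obtained before without either a bound on $\dim M$ or a continuous map from $G/P$ given in advance.

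The difficulty in Theorem \ref{theorem:continuity} is that the measures $\Phi(\omega)$ may be diffuse, and may be fractal in some directions, so that there is no finite dimensional object to which Margulis' argument applies. We work with the stable leaves of a diagonal element acting on the suspension. Using normal forms \cite{KS,Me}, we attach to each leaf a nilpotent Lie group and lift the leafwise measure to that group. Measurable frames built from normal forms also appear in \cite{BEFR}. The entropy formula of \cite{BRW1} shows that the lifted measure is a product, and we can then follow the high entropy method of Einsiedler and Katok \cite{EK1,EK2}. The outcome is that the leafwise measure depends smoothly on the $G$ coordinate. A recurrence argument turns this statement about leaves into continuity of $\Phi$.

\noindent{\bf Remark:} We use $C^\infty$ regularity because normal forms need more derivatives than the ratio of the Lyapunov exponents, and we have no bound on that ratio. We do not know whether, in the second case of Corollary \ref{corollary:alternative}, a minimal set $Y$ must map continuously onto a flag manifold of positive dimension.

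Section \ref{section:preliminaries} fixes notation and states the results we use from smooth ergodic theory. Section \ref{section:frames} constructs the nilpotent groups, and section \ref{section:measures} studies the lifted measures. Theorem \ref{theorem:continuity} is proved in section \ref{section:continuity}. The last section contains the proofs of Theorem \ref{theorem:smoothness} and of the applications.

\section{\bf Preliminaries}
\label{section:preliminaries}

\subsection{\bf Roots}

Let $A=\exp\fa$ be a maximal split Cartan subgroup of $G$ contained in $P$. We evaluate elements of $\fa^*$ on $A$ by means of the logarithm, and write $\fg_\beta$ for the restricted root spaces. We use the standard facts that $A$ acts ergodically on $G/\Gamma$, and that $\Gamma$ acts ergodically, minimally and proximally on every flag manifold. The rank assumption enters through the next lemma.

\begin{lemma}
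\label{lemma:roots}
Every root $\beta$ is a sum of two non-proportional roots $\beta_1,\beta_2$ with $[\fg_{\beta_1},\fg_{\beta_2}]=\fg_\beta$. Also $[\fg_\beta,\fg_\beta]=\fg_{2\beta}$.
\end{lemma}

\begin{proof}
The irreducible component containing $\beta$ has rank at least two, so there is a root $\beta_1$, not proportional to $\beta$, with $\langle\beta,\beta_1\rangle>0$. Then $\beta_2=\beta-\beta_1$ is a root. Complete a nonzero $E\in\fg_{\beta_1}$ to an $\mathfrak{sl}_2$-triple whose semisimple element is the coroot of $\beta_1$. In the module $\bigoplus_j\fg_{\beta+j\beta_1}$ the space $\fg_\beta$ has positive weight, so it equals $\ad(E)\fg_{\beta_2}$. The same argument with $E\in\fg_\beta$ proves the second statement.
\end{proof}

\subsection{\bf The suspension}

Let $X=(G\times M)/\Gamma$, where $(g,x)\gamma=(g\gamma,\gamma\inv x)$. The group $G$ acts by $h(g,x)=(hg,x)$. We usually write a point of $X$ by choosing a lift $z=(g,x)$.

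Fix a Riemannian metric on $M$ and a fundamental domain for $\Gamma$ as in \cite[Section 3.7]{FM}. Transporting the metric by $\Gamma$ gives a metric $\langle\,,\rangle_g$ on $M$ for every $g\in G$. If $h$ ranges over a compact subset of $G$, then $\langle\,,\rangle_g$ and $\langle\,,\rangle_{hg}$ differ by an element of $\Gamma$ whose word length is bounded by an integrable function of $g\Gamma$. This function is bounded on compact sets. In our coordinates $G$ does not move the point $x$; it only changes the metric in which $M$ is measured. The resulting cocycles on the bundles of jets of functions on $M$ are log-integrable for every measure that projects to Haar measure on $G/\Gamma$.

We call a probability measure $\mu$ on $X$ {\em admissible} if it is $A$-invariant and $A$-ergodic and projects to Haar measure. Its conditional measures on the fibers are measures $\nu_g\in\Prob(M)$ with $\nu_{g\gamma}=\gamma\inv_*\nu_g$ and $\nu_{ag}=\nu_g$ almost everywhere, for each $a\in A$.

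\subsection{\bf Leaves and entropy}
\label{subsection:leaves}

Let $\mu$ be admissible. The higher rank Oseledets theorem splits $T_xM$ into spaces $E^\lambda(z)$, indexed by the fiberwise Lyapunov functionals $\lambda\in\fa^*$. Let $\cL$ be the set of roots and nonzero fiberwise functionals. Call $a\in A$ {\em generic} if it acts ergodically on $(X,\mu)$ and no nonzero element of the additive group generated by $\cL$ vanishes at $a$. By \cite{PS}, the other elements lie in countably many affine hyperplanes. A {\em cone} is a set
$$\cC=\{\lambda\in\fa^*:\lambda(a)<0\text{ for all }a\in F\},$$
where $F$ is a nonempty finite set of generic elements. Let $U^\cC$ be the unipotent subgroup whose roots are those in $\cC$.

We use the following facts from \cite{BRW1}, which extends the theory of Ledrappier and Young \cite{LY} to abelian actions on noncompact manifolds. That this theory applies to $X$ is shown in \cite{BRW2}; see also \cite[Section 2]{ABZ}.

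\begin{enumerate}
\item Through almost every $z=(g,x)$ there is a leaf $W^\cC(z)=U^\cC g\times V^\cC(z)$, where $V^\cC(z)\subset M$ is a connected, injectively immersed $C^\infty$ manifold tangent to $\bigoplus_{\lambda\in\cC}E^\lambda(z)$. The leaves are $A$-equivariant, depend only on $\cC\cap\cL$, and increase with it. If $a$ is negative on $\cC\cap\cL$, its powers contract compact subsets of the leaves exponentially in the leaf metric.

\item The leaves carry leafwise measures $\mu^\cC_z$. These are Radon measures defined up to a scalar, equivariant and constant along leaves. If $\cC'\subset\cC$, then $\mu^\cC_z$ disintegrates into the measures $\mu^{\cC'}_y$.

\item Let $c$ be generic and negative on $\cC\cap\cL$, and put $f=c\inv$. There is a measurable partition $\xi$ which is {\em increasing}, meaning that $f\inv\xi$ refines $\xi$, and {\em subordinate to $W^\cC$}, meaning that $\xi(z)$ is almost surely a relatively compact neighborhood of $z$ in its leaf. The conditional measure $\mu^\xi_z$ is the normalized restriction of $\mu^\cC_z$. The number $h(\cC)=H(f\inv\xi\mid\xi)$ is finite and independent of $\xi$. For $\cC=\{\lambda:\lambda(c)<0\}$ it is the entropy $h_\mu(f)$.

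\item \cite[Theorem 13.1]{BRW1} The number $h(\cC)$ is the sum of the contributions of the coarse Lyapunov exponents in $\cC$. In particular $h(\cC)=h(\cC_1)+h(\cC_2)$ if $\cC\cap\cL$ is the disjoint union of $\cC_1\cap\cL$ and $\cC_2\cap\cL$.
\end{enumerate}

By recurrence, the atoms $(f^{-n}\xi)(z)$ shrink to $z$ and the atoms $(f^n\xi)(z)$ exhaust the leaf. By the ergodic theorem,
\begin{equation}
\label{equation:information}
-\frac1n\log\mu^\xi_z\big((f^{-n}\xi)(z)\big)\longrightarrow h(\cC)\quad\text{almost everywhere.}
\end{equation}
We call a point {\em typical} if it lies in a conull set on which the statements made so far hold. This set will be shrunk as we go. It has full leafwise measure in almost every leaf. The symbol $\propto$ means equality of measures up to a positive scalar.

\section{\bf Nilpotent Groups on Stable Leaves}
\label{section:frames}

In this section we attach a nilpotent Lie group to each stable leaf, and show that all smaller leaves are orbits of its subgroups. Here and in the next section we fix an admissible $\mu$ and a generic $c\in A$. We write $W(z)=Ng\times V(z)$ for the leaf of the cone $\{\lambda(c)<0\}$, and $E(z)=T_xV(z)$.

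\subsection{\bf Polynomials on a leaf}

A linear function on $E(z)$ that factors through the projection to $E^\lambda(z)$ is given the {\em weight} $-\lambda(c)>0$. The weight of a polynomial is the largest total weight of its monomials.

The normal form theorem \cite[Theorem 2.3 and Corollary 2.4]{KS} concerns a measurable family of $C^\infty$ local contractions over an ergodic transformation, with log-integrable derivative at the origin, negative exponents, and tempered domains and $C^k$ norms. It provides measurable $C^\infty$ coordinates, tangent to the identity, in which the contractions are polynomial automorphisms that preserve the filtration of polynomials by weight. The local fiberwise stable manifolds of $c$ form such a family \cite{Ru}. Extending the coordinates by the dynamics gives diffeomorphisms $q_z:V(z)\to E(z)$ with $q_z(x)=0$ and $D_xq_z=\mathrm{id}$. Let $\cP_s(z)$ be the space of functions on $V(z)$ that are polynomials in $q_z$ of weight at most $s$, and let $\cP(z)=\bigcup_s\cP_s(z)$. Then $\cP_s(cz)=\cP_s(z)$.

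Fix a set $K\subset X$ with $\mu(K)>1/2$, with relatively compact image in $G/\Gamma$, and such that for each $k$ the maps $q_z\inv$, $z\in K$, are uniformly $C^k$ bounded on the unit ball. We will use the following consequence.

\smallskip
\noindent $(*)$ If $y,z\in K$ have the same fiberwise leaf, their $G$ coordinates are at bounded distance, and their $M$ coordinates are close enough along the leaf, then $q_y\circ q_z\inv$ maps a ball of fixed radius into the unit ball, with uniformly bounded $C^k$ norms.

\smallskip
Since $\mu(K)>1/2$, two typical orbits of a generic element visit $K$ simultaneously infinitely often. The next lemma is the analogue in our setting of \cite[Theorem 2.5]{KS}.

\begin{lemma}
\label{lemma:polynomials}
For typical $y\in W(z)$ we have $\cP_s(y)=\cP_s(z)$. For each $a\in A$ we have $\cP_s(az)=\cP_s(z)$ almost everywhere.
\end{lemma}

\begin{proof}
Give $\cP_s(z)$ the norm of the jet at $x$ of some large order, where jets on $V(z)$ are normed as a quotient of jets on $M$. Then $c$ acts by a log-integrable cocycle. Filter $\cP_s(z)$ by the order of vanishing at $x$. The successive quotients are sums of products of Oseledets spaces of $E(z)^*$, so the Lyapunov exponents on $\cP_s$ are the weights of the monomials, with multiplicity. Comparing dimensions, we see that for $s<s'$ the space $\cP_s(z)$ consists of the elements of $\cP_{s'}(z)$ of growth rate at most $s$ under $c$. Over $K$ all the norms in question are comparable. Hence every $\psi\in\cP_s(z)$ satisfies
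\begin{equation}
\label{equation:growth}
\limsup\frac1n\log\|\psi\circ q_{c^nz}\inv\|_{C^k(B_r)}\leq s\quad\text{for all }k,
\end{equation}
with $r=1$, along the times $n>0$ for which $c^nz\in K$.

Conversely, suppose $\psi\in C^\infty(V(z))$ satisfies (\ref{equation:growth}) for some $r>0$ along an infinite set of such times. Let $\psi_n$ be its Taylor polynomial of degree $d$ in the chart $q_{c^nz}$. All $\psi_n$ lie in one space $\cP_{s'}(z)$. There is $\varrho>0$ such that every $x'\in V(z)$ satisfies $|q_{c^nz}(x')|\leq e^{-\varrho n}$ for large $n$ in our set. So $\psi_n\to\psi$ pointwise if $(d+1)\varrho>s$. Thus $\psi\in\cP_{s'}(z)$, and by its growth rate $\psi\in\cP_s(z)$.

By $(*)$, condition (\ref{equation:growth}) passes from $y$ to $z$, and from $az$ to $z$, along common times of return to $K$. This proves both statements.
\end{proof}

The higher rank Oseledets theorem now gives a splitting $\cP(z)=\bigoplus_\theta\cP^\theta(z)$, where the nonzero elements of $\cP^\theta(z)$ grow under $a^n$ at the rate $\theta(a)$, for every $a\in A$. Each $\theta$ is minus a sum of fiberwise functionals that are negative on $c$. Since $c$ is generic, $\theta$ is determined by $\theta(c)$, and $\cP_s=\bigoplus_{\theta(c)\leq s}\cP^\theta$.

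A product of elements of $\cP^\theta$ and $\cP^{\theta'}$ grows at rate at most $\theta+\theta'$ in every direction, so it lies in $\cP^{\theta+\theta'}$. The space $\cP^0$ consists of the constants. For $\theta\neq0$ the elements of $\cP^\theta(z)$ decay in some direction, so they vanish at $x$. Thus $\cP(z)$ is a graded polynomial algebra. Choose homogeneous elements $t_1,\dots,t_D$ whose differentials at $x$ form a basis of $E(z)^*$. They generate $\cP(z)$ and are global coordinates on $V(z)$. The degree of $t_i$ is $-\lambda_i$, where $\lambda_i$ is a fiberwise functional.

\subsection{\bf Frames}
\label{subsection:frames}

Let $\cN_F$ be the group of algebra automorphisms of $\cP(z)$ that preserve every $\cP_s(z)$ and act trivially on the associated graded algebra. This is a unipotent algebraic group acting on $V(z)$. Its Lie algebra is spanned by the monomial vector fields $t^k\partial_i$ whose {\em exponent} $\lambda_i-\sum_jk_j\lambda_j$ is negative on $c$.

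Identify $W(z)$ with $N\times V(z)$ by $(u,x')\mapsto(u\inv g,x')$, and let $\pi:W(z)\to N$ be the first coordinate. The group $\cN=N\times\cN_F$ acts on $W(z)$, where $N$ acts by left translation of $u$. We also write $\pi$ for the projection $\cN\to N$. By Lemma \ref{lemma:polynomials}, $\cN$ depends only on the leaf, as a group of transformations of it. What depends on $z$ is the grading of its Lie algebra by roots and exponents. This grading is the Oseledets splitting for the action of $A$. For a cone $\cC$, let $\cN_z^\cC$ be the connected subgroup whose Lie algebra is the sum of the pieces with exponent in $\cC$. The Lie algebra of the stabilizer of $z$ is spanned by the fields $t^k\partial_i$ with $k\neq0$, so it is graded.

Let $y=(u\inv g,x')\in W(z)$ be typical. The gradings of $\cP$ at $y$ and at $z$ split the same filtration. So there is a unique $v\in\cN_F$ that carries the grading at $z$ to the grading at $y$. It carries the ideal of $x$ to the ideal of $x'$. Define the {\em frame}
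$$\iota_z(y)=(u,v)\in\cN.$$
Then $\iota_z(y)z=y$ and $\iota_z(y')=\iota_y(y')\iota_z(y)$. Conjugation by $\iota_z(y)$ carries the grading of the Lie algebra at $z$ to the grading at $y$. The map $\iota_z$ is only measurable, and in general it is not locally bounded.

\begin{lemma}
\label{lemma:orbits}
Let $\cC$ be a cone defined by a set $F$ containing $c$. For typical $z$, the leaf $W^\cC(z)$ is the orbit $\cN_z^\cC z$ and is a closed submanifold of $W(z)$. For typical $y\in W^\cC(z)$ we have $\iota_z(y)\in\cN_z^\cC$.
\end{lemma}

\begin{proof}
Both claims are clear for the factor $N$. If $\lambda_i\notin\cC$, there is $a\in F$ with $\lambda_i(a)>0$. At the times when $a^nz\in K$, the function $t_i$ tends to zero uniformly on the unit ball of the chart $q_{a^nz}$. Every point of $V^\cC(z)$ eventually lies in that ball, so $t_i$ vanishes on $V^\cC(z)$. Hence $V^\cC(z)$ lies in the coordinate subspace $\{t_i=0\text{ for }\lambda_i\notin\cC\}$, and is open in it by dimension. Both families are equivariant under $c$, which contracts $V(z)$ to $x$, so by recurrence they are equal. A monomial field with exponent in $\cC$ is tangent to this subspace, because $\cC$ is closed under addition. The fields $\partial_i$ with $\lambda_i\in\cC$ are among these. So the subspace is the orbit of $x$.

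If $y\in W^\cC(z)$ and $a\in F$, then $a^ny$ and $a^nz$ approach each other along the leaf. By $(*)$, each element of $\cP$ has the same growth rate under $a$ at $y$ as at $z$. So $v$ preserves the filtration of $\cP$ by $\theta(a)$, and the graded components of $\log v$ have exponents $\lambda$ with $\lambda(a)\leq0$. Since $a$ is generic the inequality is strict.
\end{proof}

\subsection{\bf Intervals}
\label{subsection:intervals}

Consider the finitely many rays in $\fa^*$ that contain an exponent of $\cN$. Choose a generic $b\in A$ such that the slopes $\chi(b)/|\chi(c)|$ of these rays are distinct, and list them as $\chi_1,\dots,\chi_\ell$ in order of slope. For an interval $I\subset\{1,\dots,\ell\}$, the rays indexed by $I$ are those in the cone defined by $c$, $bc^{s}$ and $(bc^{s'})\inv$, for suitable generic choices of the last two elements. We write $W^I$, $\mu^I_z$, $\cN^I$, $U^I$ and $h(I)$ for the associated objects, and replace $I$ by $i$ when $I=\{i\}$. If $\chi_i$ does not meet $\cL$, then $W^i(z)$ is a point.

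Let $e$ be an endpoint of $I$ and let $I'=I\setminus\{e\}$. The slope of a sum lies between the slopes of the summands, strictly so if they differ. Therefore $\cN^I=\cN^{I'}\rtimes\cN^e$. Let $\pr:\cN^I\to\cN^e$ be the projection. The stabilizer of $z$ is graded, so $wz\mapsto\pr(w)z$ is a well-defined smooth map from $W^I(z)$ to $W^e(z)$ whose fibers are the orbits of $\cN^{I'}$. For typical $y\in W^I(z)$, Lemma \ref{lemma:orbits} gives
$$W^{I'}(y)=\iota_z(y)\cN^{I'}z=\cN^{I'}y,\qquad W^e(y)=\iota_z(y)\cN^ez.$$
Let $p:W^I(z)\to L(z)$ be the quotient map onto the space of $\cN^{I'}$-orbits. It follows that $p$ depends only on the leaf, that its fibers through typical points are the leaves $W^{I'}$, and that it maps $W^e(y)$ homeomorphically onto $L(z)$ for every typical $y$.

\section{\bf Leafwise Measures}
\label{section:measures}

We now lift the leafwise measures to $\cN$ and find a large group that preserves them. The first two subsections follow the scheme of \cite{EK1,EK2}. In the homogeneous setting, the product structure comes from elements that act isometrically on a leaf. Such elements are not available here, and we use entropy in their place. We put $f=c\inv$.

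\subsection{\bf Invariance under holonomy}

\begin{proposition}
\label{proposition:holonomy}
Let $I,e$ and $p$ be as in subsection \ref{subsection:intervals}. For typical $y\in W^I(z)$ we have $p_*\mu^e_y\propto p_*\mu^e_z$.
\end{proposition}

\begin{proof}
Let $\xi$ be increasing and subordinate to $W^I$. Intersecting its atoms with the leaves $W^{I'}$ and $W^e$ gives increasing partitions $\xi'$ and $\xi^e$ subordinate to those leaves. Put
$$A_n(z)=(f^{-n}\xi)(z),\qquad C_n(z)=(f^{-n}\xi^e)(z),\qquad\sigma_z=p_*\mu^\xi_z,$$
and $r_n(z)=\sigma_z(pC_n(z))/\mu_z^{\xi^e}(C_n(z))$. This is almost surely positive, since $pC_n(z)$ is a neighborhood of $p(z)$. We will show that at most small scales $\sigma_z$ looks like $p_*\mu^e_z$.

{\bf Step 1: For every $\delta>0$, $\mu\{r_n\geq e^{-\delta n}\}\to1$.}

Let $\Omega_n$ be the set of $y$ with $\mu^{\xi'}_y((f^{-n}\xi')(y))\leq e^{-n(h(I')-\delta)}$. By (\ref{equation:information}), $\mu(\Omega_n)\to1$. So, with probability tending to one, $\Omega_n$ carries at least half of the conditional measure of $A_n(z)$. An atom of $\xi'$ lies in a fiber of $p$, and meets $A_n(z)$ in at most one atom of $f^{-n}\xi'$. Integrating over the atoms of $\xi'$ gives
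$$\tfrac12\mu^\xi_z(A_n(z))\leq e^{-n(h(I')-\delta)}\sigma_z(pA_n(z)).$$
Since $h(I)=h(I')+h(e)$, we get $\sigma_z(pA_n(z))\geq e^{-n(h(e)+3\delta)}$ with probability tending to one.

The probability that $pA_{n+k}(z)\subset pC_n(z)$ does not depend on $n$, by invariance of $\mu$, and it tends to one as $k\to\infty$. Take $k=\lceil\sqrt n\rceil$ and apply (\ref{equation:information}) to $\xi^e$. We find that $r_n\geq e^{-5\delta n}$ with probability tending to one. As $\delta$ is arbitrary, this is the claim.

{\bf Step 2: Comparison at most scales.}

Fix $k\geq1$. The measure $\sigma_z$ is the same for all $z$ in an atom of $\xi^e$. Transport it to that atom by $p\inv$. On $C_{2kj}(z)$ we then have two probability measures, obtained by normalizing $\mu^{\xi^e}_z$ and $\sigma_z$. Let $a_D$ and $b_D$ be the masses they give to an atom $D$ of $f^{-2k(j+1)}\xi^e$, and put $\alpha_j(z)=\sum_D\sqrt{a_Db_D}\in(0,1]$. Then
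$$\Lambda_n=\sqrt{r_{2kn}/r_0}\,\prod_{j<n}\alpha_j\inv$$
is a martingale of mean one for the filtration $f^{-2kn}\xi^e$. In particular $\mu\{\Lambda_n\leq e^{\delta n}\}\to1$ for every $\delta>0$. Since $r_0\leq1$,
$$\sum_{j<n}(1-\alpha_j)\leq-\sum_{j<n}\log\alpha_j\leq\log\Lambda_n-\tfrac12\log r_{2kn}.$$
By Step 1, $\frac1n\sum_{j<n}(1-\alpha_j)$ tends to zero in probability, and so in $L^1$. Hence $\int(1-\alpha_j)\,d\mu$ is arbitrarily small for some arbitrarily large $j$. When $\alpha_j$ is close to one, $\sum_D|a_D-b_D|$ is small, and so is the mass left outside the atoms $D$.

{\bf Step 3: Passing to the limit.}

Let $\sigma^{(n)}_z$ be the image under $p$ of the restriction of $\mu^I_z$ to $(f^n\xi)(z)$. Apply $f^{2kj+k}$ to the conclusion of Step 2. It then compares $\sigma_z^{(2kj+k)}$ with $p_*\mu^e_z$ on the set $p((f^k\xi^e)(z))$, divided into the images of the atoms of $f^{-k}\xi^e$ and a remainder. The error can be made as small as we like after $k$ is fixed. So we can choose $n_k\geq k$ with the following property outside a set of measure $2^{-k}$. If $\sigma_z^{(n_k)}$ and $p_*\mu_z^e$ are normalized to give mass one to $p\xi^e(z)$, then their masses on these pieces differ by at most $1/k$ in total.

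Almost every $z$ has this property for all large $k$. The sets $(f^k\xi^e)(z)$ exhaust $W^e(z)$, and the atoms of $f^{-k}\xi^e$ shrink to points. Therefore the normalized measures $\sigma^{(n_k)}_z$ converge to $p_*\mu^e_z$ against every function in $C_c(L(z))$. If $y\in W^I(z)$ is typical, then $(f^n\xi)(y)=(f^n\xi)(z)$ for large $n$. So $\sigma^{(n_k)}_y\propto\sigma^{(n_k)}_z$ for large $k$, and the two limits are proportional.
\end{proof}

\subsection{\bf The product formula and the invariance group}

Define $m^I_z=(\iota_z)_*\mu^I_z$. This is a Radon measure on $\cN^I_z$, and the orbit map $w\mapsto wz$ sends it back to $\mu^I_z$. For typical $z$ its support contains the identity. We omit $z$ when it is fixed, and write $m$ for the measure of the full interval. The symbol $*$ denotes the image of a product measure under multiplication.

\begin{proposition}
\label{proposition:product}
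If $e$ is either endpoint of $I$ and $I'=I\setminus\{e\}$, then $m^I_z\propto m_z^{I'}*m_z^e$ for almost every $z$.
\end{proposition}

\begin{proof}
Fix a typical $z$ and write $\iota=\iota_z$. By Lemma \ref{lemma:orbits}, two typical points of $W^I(z)$ lie on the same leaf $W^e$ if and only if their frames lie in the same left coset of $\cN^e$. The same holds for $W^{I'}$ and $\cN^{I'}$. So the conditional measures of $m^I$ on these cosets are $\iota_*\mu^e_y$ and $\iota_*\mu_y^{I'}$. Moreover, on typical points $\pr\circ\iota$ is a measurable function of $p$. By Proposition \ref{proposition:holonomy}, $\pr_*\iota_*\mu^e_y\propto\pr_*\iota_*\mu^e_z=m^e$.

In the coordinates $(w,v)\mapsto wv$ on $\cN^{I'}\times\cN^e$, all conditional measures of $m^I$ in the variable $v$ are therefore proportional to $m^e$. Hence $m^I=\rho*m^e$ for a Radon measure $\rho$ on $\cN^{I'}$. For $\mu_z^I$-almost every $y$, with $\iota(y)=wv$, we then have $\iota_*\mu^{I'}_y\propto\rho v$ and $\iota_*\mu^e_y\propto wm^e$. Since $\iota_y=\iota(\cdot)(wv)\inv$, it follows that
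$$m_y^{I'}*m_y^e\propto(\rho w\inv)*(wm^e(wv)\inv)=m^I(wv)\inv\propto m^I_y.$$
This is the formula at $y$.
\end{proof}

Consequently $m^I$ is proportional to the convolution of the $m^i$, $i\in I$, taken in any order whose initial segments are intervals. Let
$$H=\{h\in\cN:hm=m\},\qquad H^i=H\cap\cN^i.$$
Let $S_i$ be the smallest closed connected subgroup of $\cN^i$ containing $\supp m^i$, and let $S$ be the group generated by the $S_i$. The measure $m$ is carried by $S$.

\begin{proposition}
\label{proposition:invariance}
For almost every $z$:
\begin{enumerate}
\item $H$ is connected and its Lie algebra is graded;
\item $H^i$ is contained in $S_i$ and preserves $m^i$ under left translation;
\item $H$ is normal in $S$, and $[S_i,S_j]\subset H$ for $i\neq j$.
\end{enumerate}
In particular $S/H$ is the direct product of the groups $S_i/H^i$.
\end{proposition}

\begin{proof}
The group $H$ is closed and depends equivariantly on $z$. Its Lie algebra $\fh$ is an invariant measurable subbundle, so it is the sum of its intersections with the Oseledets spaces. Suppose $H$ is not connected. Then the infimum of $\|\log h\|$ over $h\in H\setminus H^0$ is a positive finite function of $z$ which tends to zero along $c^nz$. This contradicts recurrence, and $(1)$ follows.

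For $(2)$, write $m$ as a convolution with $m^i$ in the first position. Left translation by $\cN^i$ affects only that factor, so $H^i$ preserves $m^i$. As $1\in\supp m^i$, we get $H^i\subset S_i$.

Changing $z$ to a typical $y\in W(z)$ translates $m$ on the right, so $H$ depends only on the leaf. Put $w=\iota_z(y)$. Both $\fh$ and $\Ad(w)\fh$ are graded for the grading at $y$. They have the same associated graded space for the filtration by weight, on which $\Ad(w)$ acts trivially. So they are equal. Thus $\supp m^i$ normalizes $H$. Normalizers of connected subgroups and centralizers in a simply connected nilpotent group are connected. Hence $S$ normalizes $H$, and it remains to show that $u\in\supp m^i$ and $v\in\supp m^j$ commute modulo $H$ when $i<j$.

Let $J=\{i+1,\dots,j-1\}$. If $J$ is empty, then $\cN^i$ and $\cN^j$ commute. Otherwise Proposition \ref{proposition:product} gives
$$m^i*m^J\propto m^J*m^i,\quad m^j*m^J\propto m^J*m^j,\quad m^J*m^i*m^j\propto m^J*m^j*m^i.$$
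Disintegrate along the cosets of $\cN^J$, which is normalized by $\cN^i$ and $\cN^j$ and contains their commutators. We obtain
$$um^J=m^Ju,\qquad vm^J=m^Jv,\qquad m^Juv=m^Jvu,$$
at first up to constant factors and for almost all $u,v$. By continuity the identities hold on the supports, and taking $u=v=1$ shows that the factors are one. Hence $uvm^J=vum^J$. Writing $m$ as a convolution that begins with $m^J$, we conclude that $(vu)\inv uv\in H$.

The images of the $S_i$ in $S/H$ commute and belong to distinct rays, so their product is direct.
\end{proof}

\subsection{\bf The projection to the base}

\begin{lemma}
\label{lemma:base}
For almost every $z$ we have $\pi(S)=N$, and hence $\pi(S_i)=U^i$ for every $i$.
\end{lemma}

\begin{proof}
Let $\eta$ be an increasing partition of $G/\Gamma$ subordinate to the orbits of $N$, pulled back to $X$. The conditional measures of Haar measure on its atoms are restrictions of Haar measure on $N$, and $h_0=H(f\inv\eta\mid\eta)$ is finite. Let $\xi$ be an increasing partition subordinate to $W$ that refines $\eta$, and put $h=H(f\inv\xi\mid\xi)=h_\mu(f)$. We first show that
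\begin{equation}
\label{equation:independence}
H(f^{-n}\eta\mid\eta)-H(f^{-n}\eta\mid\xi)=o(n).
\end{equation}
Given $\delta>0$, choose finite partitions $\mathcal Q\leq f\inv\eta$ and $\mathcal R\leq f\inv\xi$ with $\mathcal Q\leq\mathcal R$, $H(\mathcal Q\mid\eta)\geq h_0-\delta$ and $H(\mathcal R\mid\xi)\geq h-\delta$. Write $\mathcal R_n=\bigvee_{j<n}f^{-j}\mathcal R$, and similarly $\mathcal Q_n$. The chain rule gives $H(\mathcal R_n\mid\xi)\geq n(h-\delta)$ and $H(\mathcal Q_n)\geq n(h_0-\delta)$, while $H(\mathcal R_n)\leq nh+o(n)$. So the mutual information of $\xi$ with $\mathcal R_n$, and therefore with $\mathcal Q_n$, is at most $\delta n+o(n)$. Thus
$$H(f^{-n}\eta\mid\xi)\geq H(\mathcal Q_n\mid\xi)\geq n(h_0-2\delta)-o(n).$$
Since $H(f^{-n}\eta\mid\eta)=nh_0$, this proves (\ref{equation:independence}).

The left side of (\ref{equation:independence}) is the integral of $D_n(z)$, the relative entropy of $\mu^\xi_z$ with respect to $\mu^\eta_z$ on the atoms of $f^{-n}\eta$. By Fatou's lemma, $\liminf D_n(z)/n=0$ almost everywhere. Suppose that $\pi(S)$ is a proper subgroup at a typical $z$. There are $\varrho>0$ and $C$ such that, for every $n$, at least half of the mass of $\mu^\xi_z$ lies in atoms of $f^{-n}\eta$ whose diameter in $N$ is at most $Ce^{-\varrho n}$. These atoms meet the submanifold $\pi(S)$, so their union has Haar measure $O(e^{-\varrho n})$. Then $D_n(z)\geq\varrho n/2-O(1)$, a contradiction. The last assertion holds because the Lie algebra of $S$ is the sum of those of the $S_i$.
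\end{proof}

\section{\bf Proof of Continuity of Boundary Maps}
\label{section:continuity}

In this section we prove Theorem \ref{theorem:continuity}. We first show that leafwise measures depend smoothly on the $N$ coordinate. We then deduce Theorem \ref{theorem:approximation} below, a statement about all admissible measures that will also be used for Theorem \ref{theorem:smoothness}.

\subsection{\bf Smoothness over the base}

\begin{defn}
Let $\pi:Z\to N$ be a smooth map from a manifold to a Lie group. A Radon measure $\sigma$ on $Z$ is {\em smooth over $N$} if $\pi_*(\varphi\sigma)$ has a smooth density for every $\varphi\in C_c^\infty(Z)$.
\end{defn}

By the closed graph theorem, the density then depends continuously on $\varphi$ in the $C^\infty$ topologies. If $\sigma$ is carried by a closed submanifold, it is smooth over $N$ on $Z$ if and only if it is so on the submanifold.

\begin{lemma}
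\label{lemma:permanence}
\begin{enumerate}
\item If $\sigma_1$ and $\sigma_2$ are smooth over $N_1$ and $N_2$, then $\sigma_1\times\sigma_2$ is smooth over $N_1\times N_2$.
\item Let $H$ and $N$ be simply connected nilpotent groups, and let $Z\to B$ be a principal $H$-bundle. Let $\pi:Z\to N$ be equivariant for a homomorphism $H\to N$ with normal image $N_1$. A Radon measure on $B$ is smooth over $N/N_1$ if and only if its $H$-invariant lift to $Z$ is smooth over $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(1)$, use a partition of unity and Fourier series to write a test function as a sum of products that converges rapidly in every $C^k$ norm.

For $(2)$, choose smooth sections of $H\to N_1$ and $N\to N/N_1$. The second identifies $N$ with $N_1\times N/N_1$. Using the first, we can choose local trivializations $H\times B$ of $Z$ in which $\pi$ is the product of $H\to N_1$ and the induced map $B\to N/N_1$. The lift is then the product of Haar measure and the given measure. Haar measure on $H$ is smooth over $N_1$, so one implication follows from $(1)$. The other follows by using product test functions.
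\end{proof}

\begin{proposition}
\label{proposition:smoothover}
For every admissible $\mu$, every generic $c$ and almost every $z$, the leafwise measure $\mu^W_z$ on $W(z)$ is smooth over $N$.
\end{proposition}

\begin{proof}
{\bf Step 1: Removing the frames.}

Put $Z=Sz$ and $Z_i=S_iz$. These are orbits of unipotent groups, so they are closed submanifolds, and they carry $\mu^W_z$ and $\mu^i_z$. Let $S_0$ be the stabilizer of $z$ in $S$. It is the product of the groups $S_0\cap S_i$.

By Proposition \ref{proposition:invariance}, $m^i$ is the lift of a measure $\bar m^i$ on $S_i/H^i$. For fixed $s_i\in S_i$, the equation
$$h_1s_1h_2s_2\cdots h_\ell s_\ell=hs_1s_2\cdots s_\ell$$
defines a polynomial map $(h_1,\dots,h_\ell)\mapsto h$ from $\prod H^i$ to $H$. In exponential coordinates ordered by weight it is triangular with unit diagonal, so it carries Haar measure to Haar measure. Therefore $m\propto m^1*\cdots*m^\ell$ is the lift of $\prod\bar m^i$ from $S/H=\prod S_i/H^i$.

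In particular $m$ is also invariant under right translation by $H$. The connected group $H\cap S_0$ must be trivial, since otherwise the image $\mu_z^W$ of $m$ under the orbit map would not be Radon. So $Z$ is a principal $H$-bundle over
$$B=S/HS_0=\prod_iB_i,\qquad B_i=S_i/H^i(S_0\cap S_i),$$
and $Z_i$ is a principal $H^i$-bundle over $B_i$. Let $\bar\mu^i$ be the image of $\bar m^i$ in $B_i$. We have shown that $\mu^i_z$ is the lift of $\bar\mu^i$ to $Z_i$, and that $\mu_z^W$ is the lift of $\prod\bar\mu^i$ to $Z$.

By Lemma \ref{lemma:base}, $N/\pi(H)=\prod U^i/\pi(H^i)$, and the map $B\to N/\pi(H)$ is the product of the maps $B_i\to U^i/\pi(H^i)$. By Lemma \ref{lemma:permanence}, it now suffices to prove that each $\mu^i_z$ is smooth over $U^i$.

{\bf Step 2: A single ray.}

There is nothing to prove unless the ray $\chi_i$ contains a root. Let $\beta$ be the shortest root in it. The leaf $W^i(z)$, the measure $\mu^i_z$ and the map $W^i(z)\to U^i$ depend only on this ray, and not on $c$. We may therefore replace $c$ by a generic element on which the roots $\beta_1,\beta_2$ of Lemma \ref{lemma:roots} are both negative, and use the groups attached to that element.

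The roots $\beta_1$ and $\beta_2$ lie in distinct rays. By Proposition \ref{proposition:invariance} and Lemma \ref{lemma:base}, the Lie algebra of $\pi(H)$ contains $[\fg_{\beta_1},\fg_{\beta_2}]=\fg_\beta$, and hence also $\fg_{2\beta}$. Since $H$ is graded, $\pi(H^i)=U^i$. Every Radon measure on $B_i$ is smooth over the trivial group, so $\mu^i_z$ is smooth over $U^i$ by Lemma \ref{lemma:permanence}.
\end{proof}

\subsection{\bf From leaves to fibers}

Call a family $(\tau_u)$ of finite positive measures on $M$ {\em smooth} if $u\mapsto\tau_u(\varphi)$ is smooth for every $\varphi\in C^\infty(M)$.

\begin{theorem}
\label{theorem:approximation}
Let $\mu$ be admissible, and let $N$ be the maximal unipotent subgroup contracted by some Weyl chamber of $A$. The following holds for almost every $g\in G$. For every $\varepsilon>0$ and every bounded open set $O\subset N$, there is a smooth family $(\tau_u)_{u\in O}$ such that
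\begin{enumerate}
\item $\tau_u(M)>1-\varepsilon$ for every $u\in O$;
\item $\tau_u\leq\nu_{u\inv g}$ for almost every $u\in O$.
\end{enumerate}
In particular $u\mapsto\nu_{u\inv g}$ agrees almost everywhere on $N$ with a continuous map.
\end{theorem}

\begin{proof}
Choose a generic $c$ in the given chamber and fix $\varepsilon$. Say that $g$ is {\em good on $O$} if a family as in the statement exists. This property involves no metric on $M$ and depends only on $g\Gamma$.

Take $\eta$ and $\xi$ as in the proof of Lemma \ref{lemma:base}. Write a typical atom of $\eta$ as $\{u\inv g:u\in D\}\times M$, with $D\subset N$. Its conditional measure is
$$\frac1{|D|}\int_D\delta_u\times\nu_{u\inv g}\,du=\int\sigma_C\,d\vartheta(C).$$
Here $C$ runs over the atoms of $\xi$ in it, $\vartheta$ is the quotient measure, and $\sigma_C$ is the normalized restriction to $C$ of the leafwise measure.

Almost every point is interior to its atom. So we can choose measurably smooth functions $0\leq\varphi_C\leq1$, compactly supported in the interior of $C$ in its leaf, with $\sigma_C(\varphi_C)>1-\varepsilon/2$. By Proposition \ref{proposition:smoothover}, $\varphi_C\sigma_C=\int\delta_u\times\tau_{C,u}\,du$ for a smooth family $(\tau_{C,u})$. For each $C$ and $j$, the $C^j$ norm of $u\mapsto\tau_{C,u}(\varphi)$ is bounded by a multiple of some $C^k$ norm of $\varphi$. Discard a set of atoms of $\vartheta$-measure less than $\varepsilon/2$, so that for each $j$ these bounds are uniform in the remaining $C$. Integrating over the remaining atoms, we obtain a smooth family
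$$\tau_u=|D|\int\tau_{C,u}\,d\vartheta(C).$$
It satisfies $(2)$, and the average of $\tau_u(M)$ over $D$ exceeds $1-\varepsilon$. So $\tau_u(M)>1-\varepsilon$ on an open set that meets $D$ in positive measure. For every $u$ in this open set, $u\inv g$ is good on a neighborhood of the identity.

It follows that there is a neighborhood $O_0$ of the identity on which a positive measure set of points of $G/\Gamma$ is good. For almost every $g$ we have
$$\nu_{u\inv g}=\nu_{(c^nuc^{-n})\inv c^ng}$$
for all $n$ and almost all $u$. So if $c^ng$ is good on $O_0$, then $g$ is good on $c^{-n}O_0c^n$. Since $c$ is ergodic on $G/\Gamma$ and contracts $N$, almost every $g$ is good on every bounded open set. We apply this to a sequence $\varepsilon\to0$.

Finally, $(1)$ and $(2)$ give $|\nu_{u\inv g}(\varphi)-\tau_u(\varphi)|\leq\varepsilon\sup|\varphi|$ for almost every $u\in O$. So, off a null set, $u\mapsto\nu_{u\inv g}$ is a locally uniform limit of continuous maps.
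\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:continuity}]
Put $\nu_g=\Phi(g\inv P)$. The measure $\int\delta_g\times\nu_g\,dg$ on $G\times M$ is $\Gamma$-invariant, and defines a $P$-invariant probability measure on $X$ that projects to Haar measure. Since $A$ is ergodic on $G/\Gamma$, almost all of its $A$-ergodic components are admissible, and $\nu_g$ is the average of their fiber measures.

Let $N$ be the unipotent radical of the parabolic subgroup opposite to $P$. Apply Theorem \ref{theorem:approximation} to each component. By Fubini's theorem and dominated convergence, for almost every $g$ the map
$$u\mapsto\nu_{u\inv g}=\Phi(g\inv uP)$$
agrees almost everywhere on $N$ with a continuous map. So $\Phi$ has a continuous version on the open set $g\inv NP/P$, and by equivariance on each of its $\Gamma$-translates. These cover $G/P$ by minimality. Two continuous versions agree wherever both are defined.
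\end{proof}

\section{\bf Flag Manifolds in Smooth Actions}

From now on we replace every boundary map by its continuous version, which is equivariant everywhere. The first subsection treats boundary maps with finitely supported values and proves Theorem \ref{theorem:smoothness}. The second proves the applications.

\subsection{\bf Finitely supported boundary maps}

\begin{proposition}
\label{proposition:cover}
Let $F$ be a measurable equivariant map from $G/P$ to the $k$-element subsets of $M$. There is a compact invariant smooth submanifold $\tilde Y\subset G/P\times M$ whose projection to $G/P$ is a smooth $k$-sheeted covering, with fiber $F(\omega)$ over almost every $\omega$.
\end{proposition}

\begin{proof}
Let $\Phi$ be the continuous version of the map that sends $\omega$ to the uniform measure on $F(\omega)$. The associated measure on $X$ has at most $k$ ergodic components for $A$. Adding the families given by Theorem \ref{theorem:approximation} for these components, we find an open set $O\subset G/P$ and a smooth family $(\tau_\omega)_{\omega\in O}$ with $\tau_\omega(M)>1-1/(2k)$ and $\tau_\omega\leq\Phi(\omega)$. The last inequality holds everywhere, by continuity.

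Choose $\omega_0\in O$ such that $\Phi(\omega_0)$ is uniform on $k$ points, and choose disjoint coordinate balls around these points. Let $\varphi_j$ be a smooth function supported in the $j$th ball and equal to one near its center. For almost every $\omega$ near $\omega_0$, and hence by continuity for all of them, $\Phi(\omega)$ is uniform on $k$ points $x_j(\omega)$, one near each center. The measure $\tau_\omega$ gives positive mass to each of these points. For a coordinate function $t$ on the $j$th ball,
$$t(x_j(\omega))=\tau_\omega(\varphi_jt)/\tau_\omega(\varphi_j),$$
so $x_j$ is smooth. The points of $G/P$ near which $\Phi$ is uniform on $k$ disjoint smooth branches thus form a nonempty open invariant set. By minimality this set is all of $G/P$.
\end{proof}

\begin{lemma}
\label{lemma:embedding}
Let $\tilde Y_0$ be a minimal closed invariant subset of $\tilde Y$. Its image $Y_0$ in $M$ is a smooth submanifold. There is a parabolic subgroup $Q\supset P$ such that $\tilde Y_0\to G/P\to G/Q$ descends to a smooth equivariant covering $Y_0\to G/Q$ with at most $k$ sheets.
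\end{lemma}

\begin{proof}
The number of points of $\tilde Y_0$ over $\omega$ is upper semicontinuous and invariant, so it is constant. Hence $\tilde Y_0$ is a union of components of $\tilde Y$. Let $j:\tilde Y_0\to M$ be the projection. Its rank is lower semicontinuous and invariant, so it is constant. Thus $\mathcal D=\ker dj$ is an invariant, integrable, smooth distribution.

Let $X_0\subset X$ be the set of $(g,x)$ with $(g\inv P,x)\in\tilde Y_0$. It is a finite cover of $G/\Gamma$ and carries a finite $P$-invariant measure of full support. Translating $\mathcal D$ by $g$ defines a continuous map $d$ from $X_0$ to a Grassmannian of $\fg/\fp$, with $d(hz)=\Ad(h)d(z)$ for $h\in P$. The only recurrent points of an element of $A$ in the Grassmannian are its fixed points, so $d$ is $A$-invariant. As $A$ has finitely many ergodic components on $X_0$, the map $d$ takes finitely many values. Each of them is therefore preserved by the identity component $P^0$.

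The identity component of the compact centralizer of $A$ acts irreducibly on every root space, because it is transitive on the unit sphere whenever the space has dimension at least two \cite{Ko}. So each value of $d$ is a sum of root spaces modulo $\fp$, and is preserved by all of $P$. Hence $d$ descends to a continuous invariant function on $\tilde Y_0$, which is constant. Call its value $\fq/\fp$. Since $\mathcal D$ is integrable, $\fq$ is a subalgebra, and so it is the Lie algebra of a parabolic subgroup $Q\supset P$.

The local branches of $\tilde Y_0$ are constant along the fibers of $G/P\to G/Q$, and these fibers are connected. So $\tilde Y_0$ is the pullback of a finite cover $Y'\subset G/Q\times M$ of $G/Q$, and the projection $Y'\to M$ is an immersion. It remains to see that this projection is injective. Suppose $(\omega,x)$ and $(\omega',x)$ lie in $Y'$ and $\omega\neq\omega'$. By proximality and compactness, there are $\gamma_n\in\Gamma$ such that $\gamma_n(\omega,x)$ and $\gamma_n(\omega',x)$ converge to the same point of $Y'$. They are distinct and have the same image in $M$, which is impossible for an immersion.
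\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:smoothness}]
Apply Proposition \ref{proposition:cover} and Lemma \ref{lemma:embedding} with $k=1$. Then $\tilde Y_0=\tilde Y$ is the graph of a smooth version of $F$, and the covering $Y_0\to G/Q$ is a diffeomorphism. Its inverse is the required embedding.
\end{proof}

\subsection{\bf Applications}

\begin{proof}[Proof of Theorem \ref{theorem:global}]
Choose a boundary map $\Phi:G/P\to\Prob(Y)$. It is continuous by Theorem \ref{theorem:continuity}. Let $t(\omega)$ be the largest mass that $\Phi(\omega)$ gives to a point. This function is upper semicontinuous and invariant, so it is a constant $t$.

In case $(1)$, the translates of $O$ cover $Y$, so $\Phi(\omega)(O)>0$ for some $\omega$. Choose $\gamma_n$ such that $\gamma_nO$ shrinks to a point $x$ and $\gamma_n\omega$ converges to some $\omega'$. Then $\Phi(\omega')=\lim(\gamma_n)_*\Phi(\omega)$ has an atom at $x$, and so $t>0$. In case $(2)$, the compact invariant set $\Phi(G/P)$ contains a point mass, and so $t=1$.

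In either case let $F(\omega)$ be the set of atoms of $\Phi(\omega)$ of mass $t$. By ergodicity its cardinality is almost everywhere a constant $k$, and $k=1$ in case $(2)$. Proposition \ref{proposition:cover} and Lemma \ref{lemma:embedding} produce a compact invariant submanifold $Y_0\subset Y$ that covers a flag manifold with at most $k$ sheets. By minimality $Y_0=Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:sink}]
A small neighborhood of an attracting periodic point is shrunk to a point by powers of the given element. If all exponents of a stationary measure are negative, then by the stable manifold theorem \cite{Ru} almost every path of the random walk shrinks some open ball to a point. In both cases part $(1)$ of Theorem \ref{theorem:global} applies to $Y=M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:alternative}]
Let $\Phi:G/P\to\Prob(Y)$ be a boundary map, which we take to be continuous. By Dani's theorem \cite{D}, every continuous equivariant map from $G/P$ onto a Hausdorff $\Gamma$-space is the projection to some $G/Q$ followed by a homeomorphism. If $Q=G$, the image of $\Phi$ is an invariant measure. Otherwise we have the required embedding.

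Suppose that $G$ is simple, that $Q\neq G$, and that the powers of $\gamma$ are equicontinuous on $Y$. They are then equicontinuous on $\Prob(Y)$, and hence on $G/Q$. By the Cartan decomposition, an unbounded sequence in $G$ is not equicontinuous on $G/Q$. So $\gamma$ generates a bounded subgroup of the discrete group $\Gamma$, and has finite order.
\end{proof}

\end{document}
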